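\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\T}{{\bf T}}
\renewcommand{\O}{{\cal O}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}
\newcommand{\tr}{{\rm tr}\,}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newenvironment{proof}{\medskip\noindent{\em Proof:}}{\hfill$\Box$\medskip}

\title{Resonant stream surfaces and unstable spectra for the Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Navier--Stokes equations on the three-torus, linearized at a steady flow which is independent of one coordinate. Under a mild nondegeneracy assumption, we prove that short-wave instability of a twisting stream surface produces unstable eigenvalues for every small viscosity, with no loss in the limiting growth rate. It follows that every analytic steady Euler flow in this class, with a Morse stream function and axial shear across a separatrix, is unstable at all large Reynolds numbers. This includes the ABC flows with exactly one vanishing coefficient.
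\end{abstract}

\noindent{\bf Keywords and Phrases:} Navier--Stokes equations, short-wave instability, non-selfadjoint operator, resonant torus, harmonic approximation, perturbation determinant, ABC flow.

\medskip
\noindent{\bf Mathematics Subject Classification:} 35P20, 35Q30, 76E09, 81Q12.

\tableofcontents

\section{Introduction}

Let $U$ be a smooth divergence free vector field on $\T^3=(\R/2\pi\Z)^3$, viewed as a steady solution of the Navier--Stokes equations with viscosity $\nu$ and a suitable force. Its stability is governed by the operator
\begin{equation}\label{Lnu}
L_\nu b=\nu\Delta b-\Pi\,(U\cdot\nabla b+b\cdot\nabla U),\qquad {\rm div}\,b=0,
\end{equation}
where $\Pi$ is the Leray projection. For $\nu>0$ its spectrum is discrete, and we write $\gamma(\nu)$ for the largest real part of an eigenvalue.

When $\nu=0$, a very general test for instability is the short-wave method of Friedlander--Vishik~\cite{FV1} and Lifschitz--Hameiri~\cite{LH1}. A wave packet with wave vector $\zeta$ and amplitude $b$ evolves along a particle path according to
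\begin{equation}\label{bas}
\dot\zeta=-M^t\zeta,\qquad \dot b=ab,\qquad a=\Big(2\frac{\zeta\zeta^t}{|\zeta|^2}-1\Big)M,\qquad M=(\partial_jU_i).
\end{equation}
By a theorem of Vishik~\cite{V}, the largest growth exponent of the solutions $b\perp\zeta$ is the essential growth bound $\mu_{\rm ess}$ of the linearized Euler group in $L^2$. Shvydkoy and Friedlander~\cite{SF} proved that in the half plane $\Re z>\mu_{\rm ess}$, the eigenvalues of $L_\nu$ converge to those of $L_0$. This leaves open the question of what becomes of the instability detected by (\ref{bas}):
\begin{quote}
{\em Does short-wave instability give rise to unstable eigenvalues of $L_\nu$, for all small $\nu>0$?}
\end{quote}
Wave packets alone cannot decide it. They grow for a long but finite time, and since $L_\nu$ is far from normal, this is compatible with a stable spectrum.

The closest rigorous result that we know of concerns columnar vortices. Albritton and O\.za\'nski~\cite{AO} constructed the ring modes of Leibovich and Stewartson~\cite{LS} as eigenfunctions of the Euler operator. In that case two symmetries reduce the problem to an ordinary differential equation. For general closed streamlines, there are formal localized modes due to Bayly~\cite{Ba}, and criteria for growth in (\ref{bas}), see~\cite{FV2},~\cite{LH2}. Modes localized on resonant stream surfaces also occur in dynamo theory, formally in~\cite{GP}, and rigorously for circular cylinders in~\cite{NV}.

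Our starting point is the work~\cite{HS} of Hitrik and Sj\"ostrand on non-selfadjoint perturbations of integrable semiclassical operators. They average the perturbation along the closed trajectories filling a rational torus, and obtain a one-dimensional Schr\"odinger operator with an imaginary potential. Near an extremum of the average, subelliptic estimates control the pseudospectrum, and a complex harmonic oscillator gives the eigenvalues. We shall see that a resonant stream surface plays the part of the rational torus for $L_\nu$.

It is essential in~\cite{HS} that the extremum is global, so that one works at the edge of the whole spectral band. This cannot be assumed here, since hyperbolic points or other stream surfaces may amplify more strongly. We replace that assumption by a counting argument for a perturbation determinant.

Roughly stated, our result is as follows. Let $U$ be independent of $x_3$, and let $\Gamma$ be a closed streamline of its horizontal part, satisfying a twist condition. If $\mu(\Gamma)>0$ is the largest Floquet exponent of (\ref{bas}) over $\Gamma$, then
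$$
\liminf_{\nu\to0}\gamma(\nu)\geq\mu(\Gamma).
$$
Apart from a condition of measure zero type, nothing is required of the rest of the flow. We also show that streamlines with $\mu(\Gamma)>0$ always exist near a separatrix of an Euler flow with axial shear. This answers the question above for such flows. We do not treat flows without a symmetry, nor planar flows, for which the twist condition fails.

\section{Statement of the main results}

\subsection{General assumptions}

We write points of $\T^3$ as $(x,x_3)$, $x\in\T^2$, and assume that
\begin{equation}\label{U}
U=(v,w),\qquad v=J\nabla\psi,\qquad \psi,\,w\in C^\infty(\T^2;\R),
\end{equation}
where $J$ is the rotation by $\pi/2$. Put $M_0=\sup\|M\|$, so that $\|a\|\leq M_0$. The third component of $\zeta$ is conserved in (\ref{bas}), and we normalize $\zeta=(\xi,1)$. Then $(x,\xi)$ follows the Hamilton flow of
$$
p(x,\xi)=v(x)\cdot\xi+w(x).
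$$
Along (\ref{bas}), $b\cdot\zeta$ is constant and $\tr a=-\frac{d}{dt}\log|\zeta|^2$.

\subsection{Closed streamlines and their growth rates}

A {\em regular streamline} is a component of a level set of $\psi$ on which $d\psi\neq0$. Near such a curve we label the streamlines by $y=\psi$. Let $T(y)$ be the period, let $\omega_1=2\pi/T$, and let $\omega_2(y)$ be the time average of $w$. Choose an angle $\theta$ with $v=\omega_1\partial_\theta$, and a function $S(y,\theta)$ with $v\cdot\nabla S=w-\omega_2$. Writing $\xi=\eta\,dy+\tau\,d\theta-dS$, we get
\begin{equation}\label{flow}
p=\tau\omega_1(y)+\omega_2(y),\qquad \dot\theta=\omega_1,\quad \dot\eta=-(\tau\omega_1'+\omega_2'),\quad \dot y=\dot\tau=0.
\end{equation}
We assume throughout that
\begin{equation}\label{H}
\begin{array}{c}
\hbox{$d\psi\neq0$ almost everywhere, and the regular streamlines}\\
\hbox{on which $\omega_1'=\omega_2'=0$ cover a set of measure zero.}
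\end{array}
\end{equation}
A regular streamline $\Gamma$ is called {\em twisting} if
\begin{equation}\label{twist}
\omega_1'\neq0,\qquad (\omega_2'/\omega_1')'\neq0\qquad\hbox{on }\Gamma.
\end{equation}
Near $\Gamma$, the resonance condition $\kappa\omega_1'(y)+\omega_2'(y)=0$ then has a unique solution $y=y_\kappa$, for $\kappa$ in an open interval. The trajectories with $y=y_\kappa$, $\tau=\kappa$ are closed, and are labelled by $\eta\in\R$.

Along such a trajectory, the monodromy matrix of $\dot b=ab$ preserves $\zeta^\perp$. It has determinant $1$ there, and its third eigenvalue is $1$. Let $e^{T\mu(y,\eta)}$ be its spectral radius. Then $0\leq\mu\leq M_0$ and $\mu$ is continuous. Where $\mu>0$, the dominant eigenvalue is real and simple, and $\mu$ is smooth. We set
$$
\mu(\Gamma)=\sup_{\eta\in\R}\mu(y,\eta),\qquad y=\psi(\Gamma).
$$
For $\sigma>0$, with $\langle\cdot\rangle$ denoting the average over the closed trajectory, we introduce the viscous growth rates
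\begin{equation}\label{mus}
\mu_\sigma(\kappa,\eta)=\mu(y_\kappa,\eta)-\sigma\langle|\zeta|^2\rangle,\qquad \mu_*(\kappa,\sigma)=\max_{\eta\in\R}\mu_\sigma(\kappa,\eta).
\end{equation}
The maximum exists because $\langle|\zeta|^2\rangle$ is a quadratic polynomial in $\eta$ with a positive leading coefficient.

\subsection{The main results}

\begin{theo}\label{main}
Assume {\rm(\ref{U})} and {\rm(\ref{H})}. Let $\Gamma$ be a twisting streamline and let $0<\mu_0<\mu(\Gamma)$. There are compact intervals $I_1\subset\R$, $I_2\subset(0,\infty)$ of positive length, with $\mu_*>\mu_0$ on $I_1\times I_2$, and a number $\iota\in\{0,1/2\}$, such that the following holds.

Let $\delta>0$, let $m$ be a large enough integer, and let $\nu m^2\in I_2$. Then for all integers $k\in mI_1$, with at most $\delta m$ exceptions, $L_\nu$ has an eigenfunction $b(x)e^{imx_3}$ whose eigenvalue lies within $\delta$ of
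\begin{equation}\label{zkm}
z_{k,m}=\mu_*(k/m,\nu m^2)-i\big((k-\iota)\,\omega_1(y_{k/m})+m\,\omega_2(y_{k/m})\big).
\end{equation}
In particular, for some $c>0$ and all small $\nu$, $L_\nu$ has at least $c/\nu$ eigenvalues in $\Re z>\mu_0$, counted with multiplicity. Thus $\liminf_{\nu\to0}\gamma(\nu)\geq\mu(\Gamma)$.
\end{theo}

When $\psi$ is a Morse function, a {\em separatrix} is a component of a level set containing a saddle point. The {\em strain rate} at a saddle point is $|\det\psi''|^{1/2}$.

\begin{theo}\label{euler}
Let $U$ be a real analytic steady solution of the Euler equations, of the form {\rm(\ref{U})}, with $\psi$ a Morse function. Assume that $\nabla w$ does not vanish identically on some separatrix $\Sigma$. Then
$$
\liminf_{\nu\to0}\gamma(\nu)>0,
$$
and $L_\nu$ has at least $c/\nu$ unstable eigenvalues for small $\nu$. If moreover $\Delta\psi\neq0$ on $\Sigma$, then $\liminf\gamma(\nu)$ is at least the smallest strain rate at a saddle point of $\Sigma$.
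\end{theo}

\begin{cor}
Let $BC\neq0$. The ABC flow
$$
U=(C\cos x_2,\ B\sin x_1,\ C\sin x_2+B\cos x_1)
$$
is linearly unstable on $\T^3$ for all small $\nu>0$. If $|B|\neq|C|$, then $\liminf\gamma(\nu)\geq|BC|^{1/2}$.
\end{cor}

Indeed, here $w=-\psi=\Delta\psi$, and at the saddle points we have $\psi=\pm(|B|-|C|)$ and $|\det\psi''|=|BC|$.

\medskip
\noindent{\it Remark.} For fixed $\nu>0$, an eigenvalue of $L_\nu$ with positive real part implies that $U$ is nonlinearly unstable in $L^2$ for the forced Navier--Stokes equations~\cite{FPS}. All the flows above are therefore nonlinearly unstable for small $\nu$.

\medskip
The paper is organized as follows. Section 3 describes the method. Section 4 constructs a global weight. Sections 5 and 6 contain the analysis near the resonant surface, and Section 7 completes the proof of Theorem~\ref{main}. Theorem~\ref{euler} is proved in Section 8. The Appendix contains a one-dimensional subelliptic estimate.

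\section{Outline of the proof}

Put $h=1/m$ and $\sigma=\nu m^2$. On fields $b(x)e^{imx_3}$, the operator $ihL_\nu$ is a non-selfadjoint perturbation, of size $h$, of the quantization of the integrable Hamiltonian $p$. For $\kappa=k/m$, the set $\{y=y_\kappa,\ \tau=\kappa\}$ is a Lagrangian cylinder filled by closed trajectories. Condition (\ref{twist}) corresponds to the isoenergetic condition of~\cite{HS}. Averaging along the closed trajectories leads to the model
$$
\mu_\sigma(\kappa,hD_y)-\frac{ic_0}{h}(y-y_\kappa)^2,\qquad c_0\neq0.
$$
On the Fourier transform side this is, up to a constant factor, a Schr\"odinger operator with an imaginary potential and with semiclassical parameter $h^{1/2}$. Near a maximum of $\mu_\sigma$ it is close to a complex harmonic oscillator.

We use this to find an exact eigenvalue near $z_{k,m}$ for a modified operator, which absorbs strongly away from $\Gamma$. Its eigenfunction decays exponentially, so it is a quasimode for the original operator with error $e^{-c/h}$. Varying $k$, we obtain about $1/h$ quasimodes with separated frequencies.

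To pass from quasimodes to eigenvalues, we use a determinant in the spirit of Tang and Zworski~\cite{TZ}. Each quasimode which is not near an eigenvalue consumes an amount $c/h$ of the trace of the positive part of $\Re L_\nu$. A priori this trace is $\O(h^{-2})$, which just fails to give a conclusion. However, almost every wave vector is sheared to infinity and is then damped by viscosity. A weight constructed by time averaging therefore reduces the trace to $o(h^{-2})$, and most of the quasimodes must correspond to eigenvalues.

\section{Semiclassical reduction and the global weight}

We use the standard semiclassical calculus on $\T^2$, as in~\cite{Zw}. We write $\|\cdot\|$ for the $L^2$ norm and $\|b\|_j=\|\langle hD\rangle^jb\|$ for the norm of $H^j_h$. The parameter $\sigma$ stays in a compact subset of $(0,\infty)$.

It is convenient to drop the divergence constraint. On $L^2(\T^2;\C^3)$, with domain $H^2$ and with $\partial_3$ replaced by $im$, let
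\begin{equation}\label{L}
L=\nu\Delta-U\cdot\nabla+(2\nabla\Delta^{-1}{\rm div}-1)M.
\end{equation}
This operator has compact resolvent. A direct computation gives
$$
{\rm div}\,Lb=(\nu\Delta-U\cdot\nabla)\,{\rm div}\,b.
$$
Hence $L=L_\nu$ on divergence free fields. Since $\nu\Delta-U\cdot\nabla$ is dissipative, every eigenfunction of $L$ with $\Re z>0$ is divergence free. It therefore suffices to study $L$. We have
\begin{equation}\label{Lsc}
L=-\frac ih\,p^w+q^w+\O_{L^2\to L^2}(h),\qquad q=a-\sigma|\zeta|^2.
\end{equation}

The next construction is a matrix version of the averaging used in~\cite{Sj} and in~\cite[Section 4]{HS}.

\begin{prop}\label{weight}
Let $\mu_0>0$ and $\varepsilon>0$. For $h$ small enough there are an isomorphism $F$ of both $L^2$ and $H^2$, with $\|F\|+\|F^{-1}\|\leq C_\varepsilon$, and a Hilbert--Schmidt operator $K$, such that
\begin{equation}\label{diss}
\Re(FLF^{-1}b,b)\leq\mu_0\|b\|^2+\|Kb\|^2,\qquad \|K\|\leq2e^{M_0},\qquad\|K\|_{\rm HS}^2\leq\varepsilon h^{-2}.
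\end{equation}
\end{prop}

\begin{proof}
Choose $\alpha\in C^\infty(\R^2;[0,2M_0])$ with $\alpha\leq\sigma|\zeta|^2$ for all the values of $\sigma$ considered, and with $\alpha=2M_0$ outside a compact set ${\cal K}\subset T^*\T^2$. Let $\Psi_t(\rho)$ be the fundamental matrix of $\dot b=(a-\alpha)b$ along $\exp(tH_p)\rho$. For $t_0\geq1$ put
$$
G=\int_0^{t_0}\Psi_t^*\Psi_t\,dt.
$$
Since the flow is affine in $\xi$, $G$ is a positive definite elliptic symbol of order $0$. It satisfies
\begin{equation}\label{lyap}
H_pG+G(a-\alpha)+(a-\alpha)^*G=\Psi_{t_0}^*\Psi_{t_0}-1.
\end{equation}
We have $|\Psi_{t_0}b|\leq e^{M_0}|\Psi_tb|$ for $t_0-1\leq t\leq t_0$, so the right hand side is $\leq e^{2M_0}G$. It is $\leq0$ outside the compact set ${\cal B}$ of points whose trajectories spend a time $\geq t_0/2$ in ${\cal K}$ during $[0,t_0]$.

Let $N(\rho)$ be the total time spent in ${\cal K}$ by the full trajectory of $\rho$. By (\ref{H}), Sard's theorem and (\ref{flow}), almost every $\rho$ lies over a regular streamline and has $\dot\eta\neq0$. Hence $N<\infty$ almost everywhere. The flow preserves volume, so
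$$
\frac{t_0}2\,{\rm vol}\,{\cal B}\leq\int_0^{t_0}{\rm vol}\big({\cal K}\cap\exp(tH_p){\cal B}\big)\,dt\leq t_0\,{\rm vol}\{\rho\in{\cal K};\,N(\rho)\geq t_0/2\}.
$$
Thus ${\rm vol}\,{\cal B}\to0$ as $t_0\to\infty$. Fix $t_0$ large, and take $\chi\in C_0^\infty(T^*\T^2;[0,1])$ equal to $1$ on ${\cal B}$, with $\int\chi^2$ small. Then $K=e^{M_0}\chi^w$ satisfies the last two bounds in (\ref{diss}).

Let $F=(G^{1/2})^w$. Modulo $\O(h):H^1_h\to L^2$ we have
$$
FLF^{-1}\equiv-\frac ih\,p^w+\widetilde q^{\,w},\qquad\widetilde q=\big(G^{1/2}q+H_pG^{1/2}\big)G^{-1/2}.
$$
By (\ref{lyap}), $\widetilde q+\widetilde q^{\,*}\leq e^{2M_0}\chi^2-2(\sigma|\zeta|^2-\alpha)$. Therefore
$$
\mu_0+e^{2M_0}\chi^2-\tfrac12(\widetilde q+\widetilde q^{\,*})\geq c\langle\xi\rangle^2,
$$
and G\aa rding's inequality gives (\ref{diss}).
\end{proof}

\section{Secular reduction near a resonant surface}

We first choose the parameters. Let $\kappa_0$ be the value of $\kappa$ corresponding to $\Gamma$. For small $\sigma$ we have $\mu_*(\kappa_0,\sigma)>\mu_0$.

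Write $g=\langle|\zeta|^2\rangle$, and consider critical points of $\eta\mapsto\mu-\sigma g$ in the set $\{\mu>0\}$. If such a point is degenerate and $\partial_\eta g\neq0$ there, then $\sigma$ is a critical value of $\partial_\eta\mu/\partial_\eta g$. The single point where $\partial_\eta g=0$ can be a degenerate critical point for at most one $\sigma$. By Sard's theorem we may thus choose $\sigma$ so that all the maximum points are nondegenerate, hence finite in number.

For nearby $(\kappa,\sigma)$, the maximum points are among the smooth continuations of these. Move to a nearby parameter value for which their number is minimal. On a small rectangle $I_1\times I_2$ around this value, $\mu_*>\mu_0$, and the maximum is attained exactly at smooth functions $\eta_1,\ldots,\eta_n$ of $(\kappa,\sigma)$, with
\begin{equation}\label{taylor}
\mu_*-\mu_\sigma(\kappa,\eta)=c_j(\eta-\eta_j)^2+\rho_j(\eta),\qquad c_j>0,\quad\rho_j=\O(|\eta-\eta_j|^3).
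\end{equation}
We shall shrink the rectangle finitely many times. All estimates below are uniform in $(\kappa,\sigma)\in I_1\times I_2$, and $\kappa=hk$ with $k\in\Z$.

Put $\omega=\omega_1(y_\kappa)$, and let $q_0(\theta,\eta)$ be the restriction of $q$ to $y=y_\kappa$, $\tau=\kappa$. For $\eta$ near $\eta_j$, Floquet theory gives a smooth nonvanishing row vector $l_j(\theta,\eta)$, $2\pi$-periodic in $\theta$, such that
\begin{equation}\label{floq}
\omega\,\partial_\theta l_j+l_jq_0=(\mu_\sigma(\kappa,\eta)+i\iota_j\omega)\,l_j.
\end{equation}
Here $\iota_j=0$ or $1/2$, according as the dominant multiplier is positive or negative. We take $\iota=\iota_1$ in (\ref{zkm}).

Let $e=\kappa\omega+\omega_2(y_\kappa)$. Then
\begin{equation}\label{Q}
p-e=\omega_1(y)\,\big(\tau-\kappa+Q(y)\big),\qquad Q=\frac{\kappa\omega_1+\omega_2-e}{\omega_1}.
\end{equation}
We have $Q(y_\kappa)=Q'(y_\kappa)=0$, and $2c_0:=\omega Q''(y_\kappa)\neq0$ by (\ref{twist}). Choose open intervals $Y''\Subset Y'\Subset Y$ containing all the $y_\kappa$, with $|Q''|\geq1/C$ on $Y$. We identify them with the corresponding annuli in $\T^2$. Extend $Q$ from $Y$ to $\R$ so that $|Q''|\geq1/C$ and all derivatives of order $\geq2$ are bounded.

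Let $W\geq0$ be smooth and constant on streamlines, with $W=0$ on $Y'$ and $W=2M_0$ outside $Y$. We put
$$
L_W=L-W,\qquad z=z_{k,m}+h^{1/2}\beta,\qquad|\beta|\leq C.
$$

\begin{lemma}\label{ell}
We have $\|b\|_2+h^{-1}\|(p^w-e)b\|\leq C(\|(z-L_W)b\|+\|b\|)$. If $\phi\in C^\infty(\T^2)$ is constant on streamlines, then $[L_W,\phi]=\O(h):H^1_h\to L^2$.
\end{lemma}

\begin{proof}
The operator $h^{-1}[p^w,\langle hD\rangle^2]$ is a semiclassical differential operator of order $2$. Taking $\Re((z-L_W)b,\langle hD\rangle^2b)$, we get
$$
\sigma\|b\|_2^2\leq\|(z-L_W)b\|\,\|b\|_2+C\|b\|\,\|b\|_2,
$$
which bounds $\|b\|_2$. Since $z+ie/h$ is bounded, (\ref{Lsc}) then bounds $(p^w-e)b$. The last statement holds because $\phi$ commutes with $p^w$.
\end{proof}

Fix $\chi\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and $\chi_0\in C_0^\infty(Y')$ equal to $1$ on $Y''$. For a small $\delta_0>0$, to be fixed in Section 6, define
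$$
\ell_jb={\rm Op}_h\Big(\chi\Big(\frac{\eta-\eta_j}{\delta_0}\Big)\chi(\tau-\kappa)\,l_j(\theta,\eta)\Big)\big(\chi_0e^{iS/h}b\big).
$$
This is a scalar function on the cylinder $\R_y\times\T_\theta$, and ${\rm Op}_h$ is the left quantization there.

\begin{prop}\label{meas}
For $h$ small enough,
\begin{equation}\label{E1}
\|b\|_2\leq C\|(z-L_W)b\|+C\sum_j\|\ell_jb\|.
\end{equation}
If $\delta_1>0$ is fixed and $b$ vanishes in the annulus $|y-y_\kappa|<\delta_1$, then
\begin{equation}\label{E2}
\|b\|_2\leq C_{\delta_1}\|(z-L_W)b\|.
\end{equation}
\end{prop}

\begin{proof}
We argue by contradiction with semiclassical measures, following the method of~\cite{Le}; see~\cite{GMMP} for the matrix-valued case. If one of the estimates fails, Lemma~\ref{ell} gives a sequence $h\to0$, with convergent parameters, such that $\|b\|=1$, $\|b\|_2\leq C$ and $(z-L_W)b\to0$. A subsequence has a semiclassical measure ${\sf m}$, with values in the nonnegative Hermitian matrices. Its trace is a probability measure on $\{p=e\}$.

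Put $\widehat q=q-W-\mu_*$, and let $\Psi_t$ now be the fundamental matrix of $\dot b=\widehat qb$ along the flow. Let $G\in C_0^\infty$ be Hermitian. Passing to the limit in $2\Re(G^w(L_W-z)b,b)$ gives
$$
\int\tr\big((H_pG+G\widehat q+\widehat q^{\,*}G)\,d{\sf m}\big)=0.
$$
Applied to $G_t=\Psi_t^*(G\circ\exp tH_p)\Psi_t$, this shows that $\int\tr(G_t\,d{\sf m})$ is independent of $t$. Hence, for every invariant Borel set $Z$,
\begin{equation}\label{inv}
\tr{\sf m}(Z)=\int_Z\tr(\Psi_t^*\Psi_t\,d{\sf m}),\qquad t\geq0.
\end{equation}
So ${\sf m}(Z)=0$ if $\Psi_t\to0$ uniformly on $Z$ as $t\to+\infty$. This applies to the following parts of $\{p=e\}$.
\begin{itemize}
\item The part outside $Y$, since $W=2M_0$ there.
\item The part where $y\in Y$ and $|y-y_\kappa|\geq s$, for any $s>0$. By (\ref{Q}) we have $|\dot\eta|=\omega_1|Q'|\geq cs$ there. Hence $\int_0^t|\zeta|^2\geq cs^2t^3-Ct$, uniformly in the initial point.
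\item The part where $y=y_\kappa$ and $\eta$ is in a compact set avoiding the $\eta_j$, since $\mu_\sigma<\mu_*$ there.
\end{itemize}
Thus ${\sf m}$ is carried by the $n$ closed trajectories $Z_j=\{y=y_\kappa,\ \tau=\kappa,\ \eta=\eta_j\}$. This is impossible under the support assumption of (\ref{E2}).

If (\ref{E1}) fails, we also have $\ell_jb\to0$, so that $\int_{Z_j}\tr(l_j^*l_j\,d{\sf m})=0$. On $Z_j$, the monodromy matrix $\Psi_T$ has a simple eigenvalue $\pm1$, with left eigenvector $l_j$. Its other eigenvalues are in the open unit disc. Therefore $\Psi_{NT}^*\Psi_{NT}$ converges to a multiple of $l_j^*l_j$ as $N\to\infty$, and (\ref{inv}) gives ${\sf m}(Z_j)=0$. This is again a contradiction.
\end{proof}

We now carry out the reduction to a scalar operator. Write $r=y-y_\kappa$. On $\T^2$, we let $r$ denote a smooth extension from $Y'$ which is constant on streamlines. On the cylinder, put
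$$
{\cal H}_j=c_j(hD_y-\eta_j)^2+i\omega\big(D_\theta-k+\iota_1-\iota_j+h^{-1}Q(y)\big)+h^{1/2}\beta.
$$

\begin{prop}\label{nf}
Let $\ell_j'=\ell_j\circ(\omega/\omega_1)$. Then
\begin{equation}\label{NF}
\ell_j'(z-L_W)=\big({\cal H}_j+\rho_j(hD_y)\big)\ell_j+R_1r+R_2(p^w-e)+hR_3.
\end{equation}
Here $R_1$, $R_2$ are $h$-pseudodifferential operators with bounded, compactly supported symbols, and $R_3=\O(1)$ in $L^2$.
\end{prop}

\begin{proof}
We have $W=0$ on ${\rm supp}\,\chi_0$. After conjugation by $e^{iS/h}$, (\ref{Q}) gives the exact identity
$$
\frac\omega{\omega_1}\,\frac ih(p^w-e)=i\omega\,(D_\theta-k+h^{-1}Q).
$$
We move $\ell_j$ to the right of this operator. The term $\omega\partial_\theta$ produces $-\omega\partial_\theta l_j$ in the symbol. Since $Q'=\O(r)$, the commutator $h^{-1}[Q,\ell_j]$ is of the form $R_1r+hR_3$.

In the remaining terms, $\omega/\omega_1=1+\O(r)$. By (\ref{Q}), on the support of the symbol of $\ell_j$, the difference $q-q_0$ is a linear combination of $r$ and $p-e$ with smooth coefficients. We may therefore replace $\omega/\omega_1$ by $1$ and $q$ by $q_0$, modulo remainders as in (\ref{NF}). Finally $z+ie/h=\mu_*+i\iota_1\omega+h^{1/2}\beta$, and (\ref{NF}) follows from (\ref{floq}) and (\ref{taylor}).
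\end{proof}

\section{Harmonic approximation and exponential decay}

The oscillator $c_jD_X^2+ic_0X^2$ on $L^2(\R)$ has the eigenvalues $(2l+1)(ic_0c_j)^{1/2}$, $l=0,1,\ldots$, where the square root has positive real part. Let $\beta_0=-(ic_0c_1)^{1/2}$. After shrinking $I_1\times I_2$, we can fix a circle ${\cal C}$ which encloses $\beta_0$, and such that $-{\cal C}$ avoids all these eigenvalues, for all values of the parameters.

\begin{lemma}\label{model}
For $\beta\in{\cal C}$, $h$ small, and $f$ a Schwartz function on the cylinder,
\begin{equation}\label{mod}
\|(hD_y-\eta_j)^2f\|+\|(h^{1/2}+|r|^{2/3})f\|\leq C_1\|{\cal H}_jf\|.
\end{equation}
\end{lemma}

\begin{proof}
Expand in a Fourier series in $\theta$, conjugate by $e^{i\eta_jr/h}$, and put $r=h^{3/4}X$. Then ${\cal H}_j$ becomes a direct sum of the operators $h^{1/2}(H+\beta)$, where
$$
H=c_jD_X^2+iV,\qquad V(X)=h^{-1/2}\omega\big(l+h^{-1}Q(y_\kappa+h^{3/4}X)\big),\quad l\in\tfrac12\Z.
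$$
We have $V'(0)=0$ and $|V''|\asymp1$. By Proposition~\ref{sub} in the Appendix,
\begin{equation}\label{sub1}
\|f''\|+\|Vf\|+\|\langle X\rangle^{2/3}f\|\leq C(\|(H+\beta)f\|+\|f\|),
\end{equation}
uniformly in $l$ and $h$. It remains to remove the last term.

If $l\neq0$, then $|V|\geq ch^{-1/2}$ for $|X|\leq R$, when $R$ is fixed and $h$ is small. Hence $\|f\|$ is at most $R^{-2/3}+Ch^{1/2}$ times the left hand side of (\ref{sub1}), and it can be absorbed.

If $l=0$, then $V\to c_0X^2$ locally uniformly. Suppose that $\|f\|=1$ and $(H+\beta)f\to0$ along a sequence $h\to0$. By (\ref{sub1}), a subsequence converges in $L^2$. Its limit is an eigenfunction of $c_jD_X^2+ic_0X^2$ with eigenvalue in $-{\cal C}$, which is impossible.
\end{proof}

\begin{prop}\label{eig}
For $h$ small enough, $L_W$ has an eigenvalue $z_{k,m}+h^{1/2}\beta$ with $\beta$ inside ${\cal C}$.
\end{prop}

\begin{proof}
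We first show that
\begin{equation}\label{res}
\|b\|\leq Ch^{-1/2}\|(z-L_W)b\|,\qquad\beta\in{\cal C}.
\end{equation}
Put $N=\|(z-L_W)b\|+h\|b\|$ and $f_j=\ell_jb$. Suppose first that $b$ is supported in the annulus $|y-y_\kappa|\leq2\delta_1$, with $\delta_1$ small.

The $y$-frequencies of $f_j$ are within $2\delta_0$ of $\eta_j$, so
$$
\|\rho_j(hD_y)f_j\|\leq C\delta_0\|(hD_y-\eta_j)^2f_j\|.
$$
The constant $C_1$ in (\ref{mod}) does not depend on $\delta_0$. We fix $\delta_0$ so small that this term can be absorbed. Then (\ref{NF}), (\ref{mod}) and Lemma~\ref{ell} give
\begin{equation}\label{s1}
\sum_j\|(h^{1/2}+|r|^{2/3})f_j\|\leq C(N+\|rb\|).
\end{equation}
Next we apply (\ref{E1}) to $rb$. By Lemma~\ref{ell}, $\|(z-L_W)rb\|\leq CN$. Moreover $\ell_jrb=r\chi(r/2\delta_1)f_j+\O_{\delta_1}(h)\|b\|$. Hence
\begin{equation}\label{s2}
\|rb\|\leq C_{\delta_1}N+C\delta_1^{1/3}\sum_j\big\||r|^{2/3}f_j\big\|.
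\end{equation}
For $\delta_1$ small and fixed, (\ref{s1}) and (\ref{s2}) give $h^{1/2}\sum\|f_j\|\leq CN$. By (\ref{E1}), $h^{1/2}\|b\|\leq CN$.

For general $b$, write $b=b'+b''$ with $b'=\chi((y-y_\kappa)/\delta_1)b$. By Lemma~\ref{ell}, both $(z-L_W)b'$ and $(z-L_W)b''$ have norm $\O(N)$. By (\ref{E2}), $\|b''\|\leq CN$. Thus $h^{1/2}\|b\|\leq CN$ in general, and (\ref{res}) follows.

Suppose now that there is no eigenvalue inside the circle. By the maximum principle, (\ref{res}) also holds for $\beta=\beta_0$, and we take this value of $\beta$. Let $\Phi_0$ be the Gaussian in the kernel of $(c_1D_X^2+ic_0X^2+\beta_0)^*$, and put
$$
\Phi=h^{-3/8}\Phi_0(h^{-3/4}r)\,e^{i(\eta_1r/h+k\theta)}.
$$
Then ${\cal H}_1^*\Phi$, $\rho_1(hD_y)\Phi$ and $rR_1^*\Phi$ are all $\O(h^{3/4})$ in $L^2$; here $\rho_1$ is cut off near $\eta_1$, which does not change (\ref{NF}). Apply (\ref{NF}) to $b=(z-L_W)^{-1}g$ and pair with $\Phi$. Using Lemma~\ref{ell} and (\ref{res}), we get
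$$
|(\ell_1'g,\Phi)|\leq Ch^{3/4}(\|b\|+\|g\|)\leq Ch^{1/4}\|g\|\qquad\hbox{for all }g\in L^2.
$$
But $\Phi$ concentrates on the trajectory $Z_1$, where the symbol of $\ell_1'$ does not vanish. So $\|(\ell_1')^*\Phi\|\geq c$, a contradiction.
\end{proof}

\begin{prop}\label{quasi}
There is a constant $t>0$ such that, for $h$ small and every integer $k\in mI_1$, there exist $z_k=z_{k,m}+\O(h^{1/2})$ and $b_k\in H^2$ with
$$
\|b_k\|=1,\qquad\|(L-z_k)b_k\|\leq Ce^{-t/h}.
$$
\end{prop}

\begin{proof}
Let $z_k$ and $b$ be the eigenvalue of Proposition~\ref{eig} and a normalized eigenfunction. Let $\phi$ be smooth, real and constant on streamlines, with $\phi=0$ on $Y''$ and $\phi=1$ outside $Y'$. As in the method of Combes and Thomas~\cite{CT}, put
$$
b^t=e^{t\phi/h}b,\qquad L^t=e^{t\phi/h}L_We^{-t\phi/h}.
$$
The conjugation leaves $p^w$ unchanged, and elsewhere replaces $hD$ by $hD+it\nabla\phi$. The only nonlocal factor in (\ref{L}) is $(1+|hD|^2)^{-1}:L^2\to H^2_h$, whose conjugate is given by a Neumann series. Hence $L^t-L_W=\O(t):H^2_h\to L^2$ for small $t$, uniformly in $h$.

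Let $\chi_1\in C_0^\infty(Y'')$ be equal to $1$ near all the $y_\kappa$. We have $(z_k-L_W)b^t=(L^t-L_W)b^t$. So (\ref{E2}) and Lemma~\ref{ell} give
$$
\|(1-\chi_1)b^t\|_2\leq C(t+h)\|b^t\|_2,\qquad\|\chi_1b^t\|_2=\|\chi_1b\|_2\leq C.
$$
For $t$ small and fixed, we conclude that $\|b^t\|_2\leq C$. Since $\phi=1$ on ${\rm supp}\,W$, it follows that $\|(L-z_k)b\|=\|Wb\|\leq Ce^{-t/h}$.
\end{proof}

\section{The perturbation determinant}

The next lemma uses the characteristic function of an almost dissipative operator, which goes back to Liv\v sic, and the canonical factorization of its determinant; see~\cite{NF},~\cite{MN}.

\begin{lemma}\label{det}
Let $A$ be a closed operator with compact resolvent in a Hilbert space. Assume that $\Re(Ab,b)\leq\|Kb\|^2$ on its domain, where $K$ is Hilbert--Schmidt and $\|K\|\leq C_0$. Let $z_1,\ldots,z_N\in\C$ satisfy
$$
C_0^{-1}\leq\Re z_k\leq C_0,\qquad|z_k-z_l|\geq C_0^{-1}\quad(k\neq l),\qquad{\rm dist}(z_k,{\rm Spec}\,A)\geq C_0^{-1}.
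$$
Suppose that there are unit vectors $b_k$ with $\|(A-z_k)b_k\|\leq e^{-s}$. Then
$$
N(s-C)\leq C\|K\|_{\rm HS}^2,
$$
where $C$ depends only on $C_0$.
\end{lemma}

\begin{proof}
The operator $A'=A-2K^*K$ satisfies $\Re(A'b,b)\leq-\|Kb\|^2$, and $z-A'$ is Fredholm of index $0$. Hence $R(z)=(z-A')^{-1}$ exists for $\Re z>0$, with norm $\leq1/\Re z$. Put
$$
\Theta(z)=1-2KR(z)K^*,\qquad{\cal D}(z)=\det\Theta(z).
$$
If $b=R(z)K^*f$, then $\Re(f,Kb)=\Re((z-A')b,b)\geq\|Kb\|^2$. Therefore
$$
\|\Theta f\|^2=\|f\|^2-4\Re(f,Kb)+4\|Kb\|^2\leq\|f\|^2.
$$
So $\Theta$ is a contraction, and $|{\cal D}|$ is bounded by $1$ and by each singular value of $\Theta$. Also $(z-A)b=K^*\Theta f$ and $f=\Theta f+2Kb$. It follows that the zeros of ${\cal D}$ are eigenvalues of $A$.

Let $g_k=(z_k-A)b_k$. Then $b_k=R(z_k)g_k+2R(z_k)K^*Kb_k$. We may assume that $s$ is large, and this identity then gives $\|Kb_k\|\geq1/C$. Applying $K$ to it gives $\Theta(z_k)Kb_k=KR(z_k)g_k$. Consequently
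\begin{equation}\label{small}
-\log|{\cal D}(z_k)|\geq s-C.
\end{equation}

As $x\to+\infty$, $xR(x)\to1$ strongly, so $-x\log|{\cal D}(x)|\to2\|K\|_{\rm HS}^2$. The factorization of bounded analytic functions in a half plane~\cite[Chapter II]{Ga} gives
$$
-\log|{\cal D}(z)|=\frac12\sum_{z'}\log\Big(1+\frac{4\,\Re z\,\Re z'}{|z-z'|^2}\Big)+\int_\R\frac{\Re z}{|z-it|^2}\,d\varrho(t).
$$
Here $z'$ runs over the zeros of ${\cal D}$ and $\varrho$ is a positive measure. There is no term linear in $\Re z$, because ${\cal D}(x)\to1$. Multiplying by $z=x\to+\infty$ and using Fatou's lemma, we get
$$
2\sum_{z'}\Re z'+\varrho(\R)\leq2\|K\|_{\rm HS}^2.
$$
The $z_k$ are separated points in a vertical strip. Hence $\sum_k|z_k-z'|^{-2}\leq C$ whenever $z'$ is at distance $\geq C_0^{-1}$ from all of them. This covers the zeros and the imaginary axis. Using $\log(1+u)\leq u$ and summing over $k$, we obtain
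$$
-\sum_k\log|{\cal D}(z_k)|\leq C\|K\|_{\rm HS}^2.
$$
Together with (\ref{small}), this proves the lemma.
\end{proof}

We can now finish the proof of Theorem~\ref{main}. We may assume that $\delta$ is small, in particular that $\delta<\min\mu_*-\mu_0$. Since $de/d\kappa=\omega_1(y_\kappa)>0$, we have
$$
\Im z_{k,m}-\Im z_{k+1,m}=\omega_1(y_{k/m})+\O(h)\geq c.
$$
Call $k\in mI_1$ exceptional if $L$ has no eigenvalue within $\delta$ of $z_{k,m}$, and let $N$ be the number of exceptional $k$.

Given $\varepsilon>0$, take $F$ and $K$ from Proposition~\ref{weight}. Apply Lemma~\ref{det} to $A=FLF^{-1}-\mu_0$, to the points $z_k-\mu_0$ with $k$ exceptional, and to the normalized vectors $Fb_k$ from Proposition~\ref{quasi}. For $h$ small enough, depending on $\varepsilon$, we can take $s=t/2h$. The constant $C_0$ depends on $\delta$ but not on $\varepsilon$. We get
$$
N\,\frac t{4h}\leq C_\delta\,\varepsilon h^{-2},
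$$
so $N\leq\delta m$ if $\varepsilon$ is small enough.

The eigenvalues so obtained have real parts $>\mu_0$. By Section 4 they are eigenvalues of $L_\nu$. They are distinct for distinct $k$, when $m$ is fixed. For small $\nu$ there are at least $c\nu^{-1/2}$ integers $m$ with $\nu m^2\in I_2$, and each contributes at least $cm$ eigenvalues. This completes the proof of Theorem~\ref{main}.

\section{Growth rates near a separatrix}

In this section we prove Theorem~\ref{euler}. The Euler equations imply that $w$ and $\Delta\psi$ are constant on streamlines. Thus $\omega_2=w(y)$, we may take $S=0$, and
$$
\Omega:={\rm curl}\,U=(-w'v,\ \Delta\psi).
$$
Since $\T^2$ is not a sphere, every maximal family of regular streamlines has a separatrix at one end at least. There $T\to\infty$, so the analytic function $\omega_1$ is not constant. Hence (\ref{H}) holds, and by Theorem~\ref{main} it suffices to find suitable twisting streamlines.

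Normalize $\psi=0$ on $\Sigma$. Choose a trajectory in $\Sigma$ on which $\nabla w\neq0$, and let $\Gamma_y$, $0<y\ll1$, be the adjacent streamlines. Then $w'(y)$ has a nonzero limit as $y\to0$. The curves $\Gamma_y$ tend to a cycle in $\Sigma$, which passes successively through saddle points with strain rates $\lambda_1,\ldots,\lambda_N$. Put $\Lambda=\log(1/y)$. Integration in Morse coordinates gives the standard estimates
\begin{equation}\label{sep}
\begin{array}{c}
\displaystyle T=\Lambda\sum\lambda_i^{-1}+\O(1),\qquad yT'\to-\sum\lambda_i^{-1},\qquad|v|^2\geq cy,\\[2mm]
\displaystyle\oint|v|^2dt=\O(1),\qquad\oint|v|^{-j}dt\asymp y^{-j/2}\quad(j\geq1).
\end{array}
\end{equation}
Here $\oint$ is the integral over one period of $\Gamma_y$. It follows that $\omega_1'\to\infty$. So $\omega_2'/\omega_1'$ is nonzero and tends to $0$. It is therefore not constant on any interval $(0,y_0)$, and $\Gamma_y$ is twisting along a sequence $y\to0$. It remains to prove the following result.

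\begin{prop}
We have $\mu(\Gamma_y)>0$ for all small $y>0$. If $\Delta\psi\neq0$ on $\Sigma$, then $\liminf_{y\to0}\mu(\Gamma_y)\geq\min\lambda_i$.
\end{prop}

\begin{proof}
Consider a closed trajectory over $\Gamma_y$, so that $\tau=\kappa=-w'/\omega_1'$. The quantities
$$
d=-\xi\cdot v=-\frac{w'T}{T'}=w'y\Lambda\,(1+o(1)),\qquad\varpi=\Omega\cdot\zeta=\Delta\psi+w'd
$$
are constant along it. Write $\xi=-d\,v/|v|^2+\widetilde\eta\,\nabla\psi$. The equation for $\xi$ gives $|d\widetilde\eta/dt|\leq C(1+|d|\,|v|^{-2})$. By (\ref{sep}), $\widetilde\eta$ oscillates by $\O(\Lambda)$ over a period. By the choice of $\eta$, we can prescribe its value at one point.

We next reduce (\ref{bas}) to a Hill equation, as in~\cite{FV2},~\cite{LH2}. The periodic vector $X=(v,d)$ satisfies $X\cdot\zeta=0$, $\dot X=MX$ and $|X|\asymp|v|$. Write a solution $b\perp\zeta$ as
$$
b=u_1\frac X{|X|^2}+u_2\frac{\zeta\times X}{|\zeta|^2}.
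$$
Then
\begin{equation}\label{hill}
\dot u_1=\varpi Pu_2,\quad\dot u_2=Ru_1,\qquad P=\frac{|X|^2}{|\zeta|^2},\quad R=-2\,\frac{\zeta\cdot(X\times\dot X)}{|X|^4}.
\end{equation}
Indeed, $u_1=b\cdot X$ gives $\dot u_1=b\cdot(\Omega\times X)$, which is the first equation. The Wronskian of two solutions equals $\det(b_1,b_2,\zeta)$. It is constant by the two identities at the end of Section 2.1, so the system has trace $0$. The coefficient $R$ is found by taking the scalar product of $\dot b=ab$ with $\zeta\times X$, for data with $u_2=0$.

We have $\zeta\cdot(X\times\dot X)=v\cdot\psi''v+d\,\xi\cdot J\dot v$. Near the $i$th saddle point, $v\cdot\psi''v=-2\lambda_i^2y+\O(|v|^3)$. Hence
\begin{equation}\label{R}
R=\frac{4\lambda_i^2y}{|X|^4}+\O\Big(\frac1{|v|}+\frac{d^2}{|v|^4}+\frac{|d\,\widetilde\eta|}{|v|^2}\Big).
\end{equation}
Away from the saddle points, the same holds with the first term omitted.

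\medskip
\noindent{\bf Case 1.} Suppose that $\Delta\psi=0$ on $\Sigma$. Then $\varpi=(w')^2y\Lambda(1+o(1))>0$. Choose $\widetilde\eta=\O(\Lambda)$. By (\ref{sep}) and (\ref{R}), we have $\varpi R=V_++V_0$ with
$$
V_+\geq0,\qquad\oint V_+\,dt\geq c\Lambda,\qquad\oint|V_0|\,dt\leq Cy\Lambda\,(y^{-1/2}+\Lambda^2)=o(1).
$$
Also $\oint P\,dt\leq\oint|X|^2dt=\O(1)$.

If $\mu(y,\eta)=0$, then (\ref{hill}) has a nonzero complex Floquet solution with a multiplier of modulus $1$. It satisfies $\frac d{dt}(P^{-1}\dot u_1)=\varpi Ru_1$ and $u_1\not\equiv0$, so
$$
\oint\big(P^{-1}|\dot u_1|^2+\varpi R\,|u_1|^2\big)\,dt=0.
$$
But then
\begin{align*}
\max|u_1|^2&\leq2\min|u_1|^2+2\oint P\,dt\oint P^{-1}|\dot u_1|^2dt\\
&\leq C\oint\big(V_+|u_1|^2+P^{-1}|\dot u_1|^2\big)\,dt\leq o(1)\max|u_1|^2,
\end{align*}
a contradiction. Hence $\mu(\Gamma_y)>0$.

\medskip
\noindent{\bf Case 2.} Suppose that $\Delta\psi\neq0$ on $\Sigma$, so that $|\varpi|\asymp1$. Choose $\widetilde\eta=\Lambda^2+\O(\Lambda)$. Call {\em corners} the arcs of $\Gamma_y$ within distance $\Lambda^{-3}$ of a saddle point, and {\em sides} the arcs between them. Each side is traversed in time $\O(\log\Lambda)$.

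In a corner we have $\xi=o(1)$, $\dot\xi=o(1)$, and $|b|=(1+o(1))|b'|$, where $b'$ is the horizontal part of $b$. By (\ref{bas}),
$$
\dot b'=-(\nabla v)\,b'-2\xi\,\frac{\dot\xi\cdot b'}{|\zeta|^2}.
$$
The coefficient matrix differs by $o(1)$ from the value of $-\nabla v$ at the saddle point. That value has the eigenvalues $\pm\lambda_i$, and its expanding direction is the stable direction $E_i$ of $v$. Fix $\varepsilon>0$. For $y$ small, a fixed narrow double cone around $E_i$ is then preserved throughout the corner, and $|b'|$ grows in it at a rate $\geq\lambda_i-\varepsilon$.

Consider the following side. On it $|v|\geq c\Lambda^{-3}$, and $P\leq C\Lambda^{-4}$ because $|\zeta|\geq|\widetilde\eta||v|$. Moreover $P\asymp\Lambda^{-4}$ where $|v|\asymp1$. With integrals taken over the side, we get from this and from (\ref{R}) that
$$
c\Lambda^{-4}\leq\overline P:=\int P\,dt\leq C\Lambda^{-4}\log\Lambda,\qquad\int|R|\,dt\leq C\Lambda^3.
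$$
In particular $\overline P\int|R|\,dt=o(1)$.

At both ends of the side, $|X|\asymp\Lambda^{-3}$. There $u_1/|X|$ and $u_2|X|/|\zeta|$ are the coordinates of $b$ in an orthonormal frame which is $o(1)$-close to $(v,Jv)/|v|$. Let $b_0$ be the initial value on the side, with $b_0'$ in the cone around $E_i$. At that point $v$ is close to the unstable direction, which is transversal to the cone. Therefore, initially,
$$
|u_2|\asymp\Lambda^3|b_0|,\qquad|u_1|\leq C\Lambda^{-3}|b_0|=o(\overline P|u_2|).
$$
Integrating (\ref{hill}), we find that $u_2$ is constant on the side up to a factor $1+o(1)$. At the end of the side, $u_1=(1+o(1))\,\varpi\overline Pu_2$. The final coordinates of $b$ thus satisfy
$$
|u_1|/|X|\geq c\Lambda^2|b_0|,\qquad|u_2||X|/|\zeta|\leq C|b_0|.
$$
So $|b|\geq|b_0|$, and $b'$ makes an angle $o(1)$ with the line spanned by $v$. That line is $o(1)$-close to $E_{i+1}$. Hence $b'$ enters the next corner inside its cone.

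By iteration, there is a solution whose norm is multiplied in each period by at least
$$
C^{-1}\exp\big((\min\lambda_i-\varepsilon)(T-\O(\log\Lambda))\big).
$$
Since $T\asymp\Lambda$, we obtain $\mu(\Gamma_y)\geq\min\lambda_i-2\varepsilon$ for $y$ small.
\end{proof}

\appendix
\section{A subelliptic estimate in dimension one}

The following bound has the role played in~\cite{HS} by the resolvent estimates of its appendix. It is of a familiar type, and we include a direct proof because uniformity in $V(0)$ is needed.

\begin{prop}\label{sub}
Let $H=cD_X^2+iV$, where $V\in C^2(\R;\R)$, $V'(0)=0$, and both $c$ and $|V''|$ lie in $[C_0^{-1},C_0]$. Then, for all Schwartz functions $f$,
$$
\|f''\|+\|Vf\|+\|\langle X\rangle^{2/3}f\|\leq C(\|Hf\|+\|f\|),
$$
where $C$ depends only on $C_0$.
\end{prop}

\begin{proof}
Put $\Phi=\langle X\rangle^{2/3}$, $N=\|Hf\|+\|f\|$ and $Z=N+\|\Phi f\|$. Note that $|V'|\asymp|X|$ and that $\Phi'$ is bounded.

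From $\Re(Hf,f)=c\|f'\|^2$ we get $\|f'\|\leq CN$. From
$$
\Re(Hf,\Phi f)=c\|\Phi^{1/2}f'\|^2+c\,\Re(f',\Phi'f)
$$
we then get $\|\Phi^{1/2}f'\|\leq CN^{1/2}Z^{1/2}$. Next,
$$
\|Hf\|^2=c^2\|f''\|^2+\|Vf\|^2+2c\,\Re(f',iV'f),
$$
and $|V'|\leq C\Phi^{3/2}$. Hence
\begin{equation}\label{A1}
\|f''\|+\|Vf\|\leq CN^{1/4}Z^{3/4}.
\end{equation}
Finally, an integration by parts gives
$$
\int\frac{(V')^2}\Phi|f|^2=-\int V\Big(\frac{V'}\Phi\Big)'|f|^2-2\Re\int V\,\frac{V'}\Phi\,f'\overline f.
$$
Here $(V')^2/\Phi\geq\Phi^2/C-C$, the function $(V'/\Phi)'$ is bounded, and $|V'/\Phi|\leq C\Phi^{1/2}$. Therefore
$$
Z^2\leq CN^2+C\|Vf\|\,(N+\|\Phi^{1/2}f'\|)\leq CN^{3/4}Z^{5/4}.
$$
So $Z\leq CN$, and (\ref{A1}) completes the proof.
\end{proof}

\end{document}
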